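# The Physical Modular Invariants of $A_r^{(1)}$ at Almost All Heights

Claude

*Autonomous unpublished manuscript*

## 0  Introduction

The level $k$ characters $\chi_\lambda$ of an affine algebra span a unitary representation of $SL_2(\mathbb Z)$, generated by the matrices $S$ and $T$ of Kac and Peterson [12]. A conformal field theory with this symmetry has a torus partition function
$$Z=\sum_{\lambda,\mu}M_{\lambda,\mu}\,\chi_\lambda\,\chi_\mu^*,\tag{1}$$
whose matrix $M$ obeys three conditions:

- its entries are non-negative integers;
- it commutes with $S$ and $T$;
- $M_{0,0}=1$, where $0$ denotes the vacuum.

Such a matrix is called a *physical invariant*. In [8] Gannon found those of $A_r^{(1)}$ which are permutation matrices, as a step towards finding all of them. In [9] he found those in which the vacuum couples only to simple currents. He predicted there that, apart from a few ranks, nothing else occurs unless $k=r-1$, $r+1$ or $r+3$. At these three levels, conformal embeddings give infinite series of exceptional invariants.

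In Section 2 we prove this prediction for every height $k+r+1$ whose odd part exceeds an absolute constant (Theorem 1). Rank and level may be of any relative size. Even heights, where the exceptional series lie, are included, and the three levels emerge from the proof. For each $r$, only $O(\log r)$ levels remain undecided.

The proof treats the Galois parity rule as a commutation relation. After conjugation by the modular group and reduction modulo 2, it becomes a relation between nearby entries of $M$. Section 3 determines the consequences of that relation by a probabilistic argument.

We end this introduction with the earlier work. The physical invariants are known at all levels for $A_1^{(1)}$ [3] and $A_2^{(1)}$ [7], and in all ranks for $k\le3$ [6,10]. The parity rule is due to [6,16,4], and its links with Fermat curves [13] are studied in [1]. Finite Heisenberg operators, which we also use, were applied to the commutant of $S$ and $T$ in [2].

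More is known about those invariants which come from module categories, a class that is a priori smaller. Following Ocneanu [15] and Schopieray [17], Gannon [11] excluded exceptional extensions above a level of order $r^{3+\epsilon}$. Edie-Michell and Gannon [5] then classified the module categories at those levels, and at all levels for $r\le6$. Our Proposition 1 is a matrix version of the argument of [15,11]. That argument does not reach the main case here, where $k$ and $r$ are comparable.

## 1  The Kac-Peterson matrices and the parity rule

Write
$$N=r+1,\qquad \kappa=k+N=2^am\ \ (m\text{ odd}),\qquad \zeta=e^{2\pi i/\kappa}.$$
Put $G=\mathbb Z/\kappa$ and $G_0=2^aG\cong\mathbb Z/m$. Let $P=\mathbb Z^N/\mathbb Z(1,\dots,1)$ be the weight lattice, $Q$ the root lattice and $W$ the Weyl group. On functions on $D=P/\kappa Q$ define
$$(\mathsf Sf)(v)=|D|^{-1/2}\sum_{v'}e^{-2\pi i(v|v')/\kappa}f(v'),\qquad (\mathsf Tf)(v)=e^{\pi i(v|v)/\kappa}f(v).\tag{2}$$
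The antisymmetric functions have the basis $\sum_w\det(w)\,\delta_{w(\lambda+\rho)}$, indexed by the set $P_+$ of level $k$ weights. In this basis $\mathsf S$ and $\mathsf T$ are scalar multiples of $S$ and $T$ [12].

Represent $\lambda+\rho$ by the integer vector whose coordinate sum lies in $\{0,\dots,N-1\}$, and reduce its coordinates mod $\kappa$. This identifies $P_+$ with the set of $N$-element subsets of $G$ whose sum lies in $\{0,\dots,N-1\}$. The vacuum is an interval $X_0$, and the simple currents are exactly the intervals.

The maps $v\mapsto\pm v+\kappa\omega$, for $\omega\in P$, form a group $\Gamma$ which acts on our basis by signed permutations. Two sets $X,Y\in P_+$ lie in the same $\Gamma$-orbit iff $Y=\pm X+c$ for some $c\in G$.

Put $\psi_\alpha(\lambda)=S_{\alpha,\lambda}/S_{0,\lambda}$. Recall that $S_{0,\lambda}>0$ and $|\psi_\alpha(\lambda)|\le\psi_\alpha(0)$. The $\psi_\alpha$ multiply by the fusion rules, which are bounded by the tensor product multiplicities.

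For a unit $\ell$ mod $2\kappa$ and $0\le d<\kappa$, let $g_\ell(d)\in\{0,1\}$ be $\lfloor\ell d/\kappa\rfloor$ mod 2. This is an even function on $G$. Let $[d]$ be the vector $(g_\ell(d))_\ell$ over $\mathbb F_2$. For $X,Y\subset G$ put
$$\epsilon(X)=\sum_{\{x,y\}\subset X}[x-y],\qquad\langle X,Y\rangle=\sum_{x\in X,\,y\in Y}[x-y].$$
Writing $+$ for the symmetric difference of two sets, we have
$$\epsilon(X+Y)=\epsilon(X)+\epsilon(Y)+\langle X,Y\rangle.\tag{3}$$

Each $\ell$ has a representative coprime to $2N\kappa$. For such a representative, write $\ell(\lambda+\rho)=w(\lambda^\ell+\rho)$ in $D$. Counting affine walls gives $\det w=(-1)^{\epsilon_\ell(\lambda)}$. The Galois symmetry [6,16,4] says that any physical invariant obeys
$$M_{\lambda^\ell,\mu^\ell}=M_{\lambda,\mu},\qquad M_{X,Y}\ne0\ \Rightarrow\ \epsilon(X)=\epsilon(Y).\tag{4}$$
The second statement is the *parity rule*.

**Definition.** A *move* of $X$ is a triple $\eta=(x,y,b)$ with $x,y\in X$ and $b\in G_0$, such that $x'=x+b$ and $y'=y-b$ lie outside $X$ and these four *sites* are distinct. We also write $\eta$ for the set of its sites, and put
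$$j(\eta)=xy-x'y'=b(b+x-y)\in G_0.$$
The move is *allowed* if $3b\neq0$.

Passing from $X$ to $X+\eta$ multiplies the eigenvalue of $T$ by $\zeta^{j(\eta)}$. It preserves the sum of $X$ and the number of its points in each coset of $G_0$. Let $\mathcal X\subset P_+$ consist of the sets which share these data with $X_0$.

## 2  The classification

Here is the plan. When $N$ or $k$ is very small, Ocneanu's argument applies. Otherwise we use the fact that $M$ commutes with the diagonal matrix of parities, and hence with its conjugates under $SL_2(\mathbb Z)$. One such conjugate gives, modulo 2, an operator which performs a single move. Each move applied to a nonzero entry of $M$ must therefore be answered by a second move that restores the parity. Off the three exceptional levels, the answer is eventually forced to be a copy of the first move. Dividing by powers of 2 carries this conclusion back to characteristic 0.

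Let $J$ and $C$ be the rotation and conjugation of the extended Dynkin diagram, and put $t(\lambda)=\sum_i i\lambda_i$. Let $k'=\kappa$ if $k$ and $N$ are both odd, and $k'=k$ otherwise. For each divisor $d$ of $N$ with $k'd$ even, there is a physical invariant
$$I[d]_{\lambda,\mu}=\#\{1\le i\le N/d:\ \mu=J^{di}\lambda,\ \ t(\lambda)+dik'/2\equiv0 \bmod N/d\}.\tag{5}$$

**Theorem 1.** *There is an absolute constant $m_0$ with the following property. Suppose that either*

*(i) $m\ge m_0$ and $k\notin\{N-2,N,N+2\}$, or*

*(ii) $\kappa\ge m_0$ and $\min(N,k)<\kappa^{1/5}$.*

*Then every physical invariant of $A_{N-1}^{(1)}$ at level $k$ has $M_{\lambda,0}=M_{0,\lambda}=0$ unless $\lambda$ is a simple current. The physical invariants are exactly the matrices $I[d]$ and $C\,I[d]$.*

*Remark 1.* The last assertion follows from the first by Theorem 2.1 of [9]. That theorem states that a physical invariant whose vacuum row and column are supported on simple currents is $I[d]$ or $C\,I[d]$, unless $(N,k)$ is one of
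$$(2,16),\ (3,9),\ (4,8),\ (5,5),\ (8,4),\ (9,3),\ (16,2).$$
Since the transpose of a physical invariant is another one, it suffices to treat either the row or the column.

*Remark 2.* The three levels must be excluded, because of the conformal embeddings
$$su(N)_N\subset so(N^2-1)_1,\qquad su(N)_{N\pm2}\subset su(N(N\pm1)/2)_1.$$
Any other level not covered has $\kappa<m_0$, or else $m<m_0$ and $\kappa\le N^5$. For given $N$ there are $O(\log N)$ of these.

**Proposition 1.** *Theorem 1 holds in case (ii).*

*Proof.* Put $n=\min(N,k)$. If $n=1$, every weight is a simple current, so assume $n\ge2$. Let $\ell=O(\log\kappa)$ be the least prime not dividing $2N\kappa$, and put $\gamma=0^\ell$. Then $M_{\gamma,\gamma}=1$ by eq.(4).

The set $\gamma$ or its complement is a progression with $n$ terms and difference $\ell$. So $\gamma$ is not a simple current, and up to a simple current its Young diagram has fewer than $\ell n^2$ boxes.

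Let $\lambda\neq0$ occur in the fusion product of $\gamma$ with its dual. As a $gl_N$ weight of sum zero, $\lambda$ has positive and negative parts which are diagrams with $p$ boxes each, where $1\le p<\ell n^2$. If $c$ is the total content of the two diagrams, then
$$T_{\lambda,\lambda}/T_{0,0}=\zeta^{pN+c},\qquad |c|\le p^2,\qquad -pN<c<pk.$$
The last inequalities hold because the diagrams together have at most $N$ rows and $k$ columns. For large $\kappa$, one of $pN+c$ and $pk-c$ therefore lies strictly between $0$ and $\kappa$. Hence $T_{\lambda,\lambda}\ne T_{0,0}$, and $M_{\lambda,0}=M_{0,\lambda}=0$.

Give the pair $(\lambda,\mu)$ the probability $M_{\lambda,\mu}S_{0,\lambda}S_{0,\mu}$. Since $SMS^*=M$, the mean of $\psi_\alpha(\lambda)\overline{\psi_\beta(\mu)}$ is $M_{\alpha,\beta}$. The mean of $|\psi_\gamma(\lambda)-\psi_\gamma(\mu)|^2$ is thus $1+1-2=0$. So $M_{0,\mu}\ne0$ implies $\psi_\gamma(\mu)=\psi_\gamma(0)$.

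By the Pieri rule, the adjoint weight occurs in the expansion of $|\psi_\gamma|^2$. Hence $\psi_{\rm adj}(\mu)=|\sum_{x\in\mu}\zeta^x|^2-1$ takes its maximal value, and $\mu$ is an interval. QED

Let $\mathcal O$ be the localization of $\mathbb Z[e^{2\pi i/m}]$ at a prime $\mathfrak p$ above 2. Let $\pi$ be the coordinate projection onto $\mathcal X$.

**Proposition 2.** *There are matrices $K_\ell$ over $\mathcal O$, commuting with $\Gamma$, with $\pi$ and with every physical invariant, such that modulo $\mathfrak p$:*

*(a) an off-diagonal entry $(K_\ell)_{X,X'}$ vanishes unless $X'=X+\eta$ for a move $\eta$;*

*(b) if $\eta$ is an allowed move of $X$, then $(K_\ell)_{X,X+\eta}\ne0$ for some $\ell$.*

*Proof.* For $\beta\in Q$ put $(\mathsf m_\beta f)(v)=\zeta^{(v|\beta)}f(v)$ and $(\mathsf t_\beta f)(v)=f(v+\beta)$. From eq.(2),
$$\mathsf S\mathsf t_\beta\mathsf S^{-1}=\mathsf m_\beta,\qquad\mathsf S\mathsf m_\beta\mathsf S^{-1}=\mathsf t_{-\beta},\qquad\mathsf T^u\mathsf t_\beta\mathsf T^{-u}=\zeta^{-u(\beta|\beta)/2}\,\mathsf m_{-u\beta}\mathsf t_\beta.$$
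Choose $u\equiv0$ mod $2^a$ with $u\equiv1$ mod $m$, and put $\mathsf U=\mathsf T^u\mathsf S\mathsf T^u\mathsf S^{-1}$. Then $\mathsf U$ commutes with $\mathsf m_\beta$ for $\beta\in mQ$.

For $\beta\in2^aQ$ we get $\mathsf U\mathsf m_\beta\mathsf U^{-1}=c_\beta\mathsf t_\beta$ for a scalar $c_\beta$. Taking $m$th powers gives $c_\beta^m=1$. As $\mathsf U$ commutes with $v\mapsto-v$, we also have $c_\beta=c_{-\beta}=c_\beta^{-1}$. So $c_\beta=1$.

Let $\mathsf E_\ell$ be multiplication by $\prod_{\alpha>0}\bigl(1-2g_\ell((v|\alpha))\bigr)$. Define $K_\ell$ as the restriction of $\frac12(1-\mathsf U\mathsf E_\ell\mathsf U^{-1})$ to the antisymmetric functions. By eq.(4) it commutes with every physical invariant. Now expand
$$g_\ell(d)=\sum_{b\in G_0}\phi_\ell(b,d)\,\zeta^{bd},\qquad\phi_\ell(b,d)=\frac1m\sum_{d'\in d+G_0}g_\ell(d')\,\zeta^{-bd'}\in\mathcal O.$$
The coefficient $\phi_\ell(b,d)$ depends on $d$ only through $d$ mod $2^a$, so multiplication by $\phi_\ell(b,(v|\alpha))$ commutes with $\mathsf U$. Therefore
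$$\mathsf U\mathsf E_\ell\mathsf U^{-1}=\prod_{\alpha>0}(1-2\mathsf h_\alpha),\qquad(\mathsf h_\alpha f)(v)=\sum_{b\in G_0}\phi_\ell(b,(v|\alpha))\,f(v+b\alpha).$$
This shows that $K_\ell$ has entries in $\mathcal O$ and commutes with $\Gamma$ and $\pi$. It also gives $K_\ell\equiv\sum_{\alpha>0}\mathsf h_\alpha$ mod $\mathfrak p$, which proves (a).

For a move $(x,y,b)$ put $d=x-y$. If $d\notin G_0$, the entry in (b) is congruent to $\phi_\ell(b,d)$. If $d\in G_0$, it is congruent to $\phi_\ell(b,d)+\phi_\ell(b',d)$, where $b'=y'-x\notin\{0,\pm b\}$.

Let $d_0\in[0,2^a)$ be the residue of $d$, and put $n=\lfloor\ell d_0/2^a\rfloor$. Put $\omega=\zeta^{-2^ab}$, which has the same order as $b$. Let $\omega_1$ be the $m$th root of unity with $\omega_1^\ell=\omega$. For $0\le i<m$,
$$g_\ell(d_0+2^ai)\equiv\lfloor(\ell i+n)/m\rfloor\equiv i+n+\overline{\ell i+n}\pmod2,$$
where the bar denotes the least residue mod $m$. Since $\sum_ii\omega^i=m/(\omega-1)$, we obtain
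$$\phi_\ell(b,d)\equiv\zeta^{-bd_0}\Bigl(\frac1{1+\omega}+\frac{\omega_1^{-n}}{1+\omega_1}\Bigr)\pmod{\mathfrak p}.\tag{6}$$
Distinct $m$th roots of unity remain distinct mod $\mathfrak p$. There are three cases.

- If $d_0=0$, take $2\ell\equiv1$ mod $m$. Then eq.(6) equals $1/(\omega+\omega^{-1})$. Its values at $b$ and $b'$ differ, because $b'\ne\pm b$.
- If $d_0=2^{a-1}$, take the same $\ell$. The bracket is $(1+\omega^{1/2}+\omega)/(1+\omega)^2$, which vanishes only if $3b=0$.
- Otherwise $d_0/2^a$ has denominator $2^s$ with $s\ge2$. Take $\ell=1+2^{s-1}m$. Then $\omega_1=\omega$ and $2n\equiv\pm1$ mod $m$, so the bracket is $(1+\omega^{-n})/(1+\omega)\ne0$. QED

**Definition.** A *coupling* is a set $\Sigma$ of pairs $(X,Y)$ of $N$-subsets of $G$, with $X\in\mathcal X$ and $\epsilon(X)=\epsilon(Y)$, which has the following property. For each $(X,Y)\in\Sigma$ and each allowed move $\eta$ of $X$, at least one of these holds:

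(I) $(X+\eta+\eta',Y)\in\Sigma$ for a move $\eta'$ of $X+\eta$ with $j(\eta')=-j(\eta)$ and $\eta'\ne\eta$ as sets;

(II) $(X+\eta,Y+\eta')\in\Sigma$ for a move $\eta'$ of $Y$ with $j(\eta')=j(\eta)$;

(III) $j(\eta)=0$ and $(X+\eta,Y)\in\Sigma$.

We call $\eta'$ a *response* to $\eta$.

**Proposition 3.** *Let $m$ be sufficiently large, $\min(N,k)\ge\kappa^{1/5}$ and $k\notin\{N-2,N,N+2\}$. Then there is an $X_*\in\mathcal X$ such that every nonempty coupling contains a pair of the form $(X_*,\pm X_*+c)$.*

We prove this in Section 3.

*Proof of Theorem 1.* By Proposition 1 we may assume the hypotheses of Proposition 3. Let $K_{\ell,j}$ be obtained from $K_\ell$ by keeping only the entries $(X,X')$ with $T_{X',X'}/T_{X,X}=\zeta^j$. It commutes with $M$ and $\pi$. It also commutes with $\Gamma$, since $\Gamma$ preserves the ratio of the values of $\mathsf T$ at $v+\beta$ and $v$ for $\beta\in Q$.

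Choose integers $c_\sigma$ so that
$$B=\Bigl(M-\sum_{\sigma\in\Gamma}c_\sigma\sigma\Bigr)\pi$$
has $B_{Y,X_*}=0$ for all $Y\in\Gamma X_*$. Suppose $B\ne0$. Divide $B$ by the largest power of 2 that divides all its entries, and put
$$\Sigma=\{(X,Y):B_{Y,X}\text{ is odd}\}.$$
This set is nonempty, and its pairs have equal parities by eq.(4).

Let $(X,Y)\in\Sigma$, let $\eta$ be an allowed move of $X$, and put $X'=X+\eta$. Take $K=K_{\ell,j(\eta)}$ with $\ell$ as in Proposition 2(b). In the identity
$$\sum_{X''}B_{Y,X''}K_{X'',X'}=\sum_{Y'}K_{Y,Y'}B_{Y',X'}$$
the term $X''=X$ is nonzero mod $\mathfrak p$. So some other term is nonzero too, and by Proposition 2(a) it yields (I), (II) or (III). Thus $\Sigma$ is a coupling, and Proposition 3 contradicts the choice of the $c_\sigma$.

Hence $B=0$. As $X_0\in\mathcal X$, the vacuum column of $M$ is supported on $\Gamma X_0$, which is the set of simple currents. QED

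## 3  The structure of couplings

Taking complements changes $\epsilon$ by a constant, sends moves to moves, and changes the sign of $j$. So we may assume $N\le k$. Each coset of $G_0$ then contains $\lfloor N/2^a\rfloor$ or $\lceil N/2^a\rceil\le(m+1)/2$ points of any $X\in\mathcal X$.

Suppose Proposition 3 fails along a sequence with $m\to\infty$, and pass to an ultraproduct. From now on $G$, $\mathcal X$ and so on denote ultraproducts, and couplings are internal sets. The numbers $m$ and $N$ are infinite, while "finite" has its standard meaning. Probabilities are taken in the Loeb measure [14], so a countable union of null events is null. We will prove the conclusion of Proposition 3 in this setting, which gives a contradiction.

Spans, lines and independence of elements of $G$ refer to their images in $V=G\otimes\mathbb Q$. An equation $px=c$ has at most $|p|$ solutions. Hence a finite-dimensional subspace of $V$ contains only countably many elements of $G$, and finitely generated subgroups of $G$ have cyclic torsion.

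For $X\in\mathcal X$ and $b\in G_0$, put $\nu(b)=\#\{x\in X:x+b\notin X\}$. This function is even and subadditive.

**Lemma 1.** *(a) At most $m/3$ elements $b\in G_0$ have $\nu(b)<N/10$.*

*(b) A monic quadratic polynomial has $o(m)$ roots in $\mathbb Z/m$.*

*Proof.* (a) Suppose the set $A$ of these $b$ is larger. For any $c\in G_0$, the sets $A$, $A+c$, $A+2c$ are not pairwise disjoint. So $c$ or $2c$ lies in $A-A$, and $\nu(2c)<2N/5$. As $m$ is odd, $\nu<2N/5$ everywhere. But the mean of $\nu$ is at least $N(m-1)/2m$.

(b) If $b_0$ is a root, any root $b$ satisfies $(b-b_0)(b-b_1)=0$ for a fixed $b_1$. One of the two factors then has additive order at most $\sqrt m$. The number of elements of such order is at most $\sqrt m$ times the number of divisors of $m$. QED

Call a move *good* if it is allowed and $j\neq0$. By Lemma 1, the good moves form a non-infinitesimal fraction of $X\times X\times G_0$. A *random move* is a uniformly chosen good move.

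The next lemma is all we need to know about the parities.

**Lemma 2.** *Let $L\subset V$ be a subspace. Let $w,w'\in G$ with $w\notin L$ and $w'\equiv qw$ mod $L$, where $q\in\mathbb Q^\times$. Let $A,A'$ be finite subsets of $G$ lying in $L$. Suppose that*
$$\sum_{z\in A}[w-z]+\sum_{z\in A'}[w'-z]+\sum_i[d_i]=0,$$
*where the last sum is finite and no $d_i$ lies in $\mathbb Q^\times w+L$. Then $|A|=|q|\,|A'|$. If $q=\pm1$, the map $x\mapsto w'+q(x-w)$ takes $A$ onto $A'$.*

*Proof.* First consider any finite relation $\sum[d]=0$. Let $\Lambda$ be a finitely generated subgroup containing its terms, and let $\chi:\Lambda\to\mathbb R/\mathbb Z$ be a character which is injective on torsion. We claim that for each line $\mathfrak l\subset V$, an even number of the terms $d$ span $\mathfrak l$ and have $\chi(d)=0$.

Identify $G$ with the even elements of $\mathbb Z/2\kappa$. Then $d=2\tilde d$, where $\tilde d$ is the class of the representative of $d$ in $[0,\kappa)$. Enlarge $\Lambda$ to contain the $\tilde d$. Let $\Omega$ be the set of its characters which are injective on torsion, and extend $\chi$ to an element of $\Omega$.

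Each unit $\ell$ gives a point $\chi_\ell\in\Omega$, the standard part of $x\mapsto\ell x/2\kappa$. If $x$ has order $n$, the mean of $e^{2\pi i\ell x/2\kappa}$ over $\ell$ is the Ramanujan ratio $\mu(n)/\varphi(n)$. This is infinitesimal when $n$ is infinite. By Weyl's criterion, the $\chi_\ell$ are equidistributed in $\Omega$.

Now $g_\ell(d)=1$ iff $\ell\tilde d/2\kappa\in[\frac12,1)$ mod 1. So the number of terms with $\chi'(\tilde d)\in[\frac12,1)$ is even at every $\chi'\in\Omega$ which kills no term $d$ of infinite order, for this number is locally constant there. Perturb $\chi$, without changing it on $\mathfrak l$, so that it kills no term of infinite order off $\mathfrak l$. Then perturb it slightly in two opposite directions that do change it on $\mathfrak l$. The terms counted differently at these two points are exactly those in the claim, which proves it.

The group generated by $w,w',A,A'$ has the form $\Lambda_0\oplus\mathbb Zu$, where $\Lambda_0$ is its intersection with $L$. Say $w\equiv pu$ mod $L$. Fix an injective character of $\Lambda_0$ and extend it by $u\mapsto\theta$. The kernel lies in a line not contained in $L$, and no $d_i$ spans that line. Extend the character to a group containing the $d_i$, keeping it injective on torsion.

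This character kills at most one of the $w-z$ and at most one of the $w'-z$. By the claim, it kills one of the former iff it kills one of the latter. The first happens for $|p|\,|A|$ values of $\theta$, and the second for $|pq|\,|A'|$ values. If $q=\pm1$, take $u=w$ and compare the two sets of values. QED

Fix a coupling $\Sigma$, and fix a response to each good move at each of its pairs. Regard a pair $Z=(X,Y)$ as a subset of two disjoint copies of $G$. Extend $\epsilon$ and $\langle\,,\rangle$ by adding over the two copies, so that $\epsilon(Z)=0$ on $\Sigma$.

A *step* consists of a good move $\eta$ and its response $\eta'$. It changes $Z$ by $\eta+\eta'$. A *play* is a sequence of steps with random moves. Call $\delta=(\delta_1,\delta_2)$ *neutral* at $Z$ if
$$|\delta|\le16,\qquad\delta_1\ne\emptyset,\qquad\epsilon(Z+\delta)=\epsilon(Z).$$
Every step is neutral. Put $R=4000$.

**Lemma 3.** *For a play $Z_0,\dots,Z_R$ from any $Z_0\in\Sigma$, there is almost surely a map $\mu(x)=\pm x+c$ such that one of the following holds:*

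*(a) $\mu\delta_1=\delta_2$ for every $\delta$ neutral at $Z_R$;*

*(b) $\mu$ has order 2, and $\mu\delta_1=\delta_1$ for every $\delta$ neutral at $Z_R$.*

*Proof.* Let step $i$ consist of $\eta_i=(x_i,y_i,b_i)$ and $\eta'_i$. Let $V_i$ be the span of all sites in the first $i$ steps. By Lemma 1, almost surely:

(P1) $x_i,y_i,b_i$ are independent mod $V_{i-1}$, and $\pm j(\eta_i)$ is not the value of $j$ on any move with sites in $V_{i-1}$.

For each $\delta$ with $|\delta|\le16$, choose in advance, if possible, a set $\xi^\delta$ of size at most $8R$ such that $\delta$ is neutral at $Z_0+\xi^\delta$. Almost surely:

(P2) for every such $\delta$, at all but 80 steps $x_i$ and $y_i$ are independent modulo the span of $V_{i-1}$, $b_i$, $\delta$ and $\xi^\delta$.

To see this, fix $\delta$ and a finite bound on the coefficients of a relation. A relation then occurs at step $i$ with conditional probability $O(1/N)$, so at 81 steps with probability $O(N^{-81})$. There are only $O(\kappa^{16})=O(N^{80})$ sets $\delta$.

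Fix a play satisfying (P1) and (P2). Let $\delta$ be neutral at $Z_R$, and let $L$ be its span. By eq.(3),
$$\Bigl\langle\,\xi^\delta+\sum_i(\eta_i+\eta_i'),\ \delta\,\Bigr\rangle=0.\tag{7}$$
Call step $i$ *free* if the independence in (P2) holds there and $V_i\cap L\subset V_{i-1}$. The number $f$ of free steps is at least $R-96$. The $3f$ vectors $x_i,y_i,b_i$ of the free steps are independent mod $L$. The $4f$ sites of their moves therefore span distinct lines in $V/L$, and none of these lines is spanned by a site of $\xi^\delta$.

List the $8R$ sites of all the $\eta_i$ and $\eta_i'$, with repetitions. By eq.(7) and Lemma 2, each of our $4f$ lines is spanned by at least one further entry of this list. If there is exactly one, call it the *partner* $\tilde w$ of the site $w$. There are $8R-4f$ further entries, so at least $12f-8R$ of them are partners and at most $16(R-f)$ are not. Thus more than $R/2$ steps are free and have a response consisting of four partners. Call these steps *regular* for $\delta$.

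Let $i$ be regular. The four sites of $\eta'_i$ satisfy a linear relation with coefficients $\pm1$. Any three sites of a free move are independent mod $L$, so the sites of $\eta_i'$ must be the partners of the four sites of a single free move $\eta_{i'}$.

If $i'>i$, then $\eta_{i'}\subset V_i+L$, which is impossible for a free step. If $i'<i$, then $\eta_i'\subset(V_{i-1}+L)\cap V_i=V_{i-1}$. This contradicts (P1), since $j(\eta_i')=\pm j(\eta_i)$. So $i'=i$.

For $w\in\eta_i$ we have $\tilde w\equiv qw$ modulo $L\cap V_i$, hence modulo $V_{i-1}$. So $\tilde w$ and $q$ do not depend on $\delta$. Since $\eta_i'\neq\eta_i$ as subsets of the two copies, we may fix a site $w_i\in\eta_i$ with $\tilde w_i\ne w_i$, independently of $\delta$. Lemma 2 applies to eq.(7) with $w=w_i$ and $w'=\tilde w_i$. Here $A=\delta_1$, and $A'$ is $\delta_1$ or $\delta_2$ according to the copy containing $\tilde w_i$.

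Now take one more step $\delta^*=\eta+\eta'$ from $Z_R$, where $\eta=(x,y,b)$ has $x,y,b$ independent mod $V_R$. The four sites of $\eta$ span distinct lines in $V/V_R$. The size of $\delta^*_2$ is $0$ or $|\delta_1^*|$. So for each $i$ regular for $\delta^*$, Lemma 2 gives $q=\pm1$. It also gives a map $\mu_i(x)=\pm x+c_i$, with $c_i\in V_R$, which takes $w_i$ to $\tilde w_i$ and $A$ onto $A'$. Each $\mu_i$ preserves the lines of $V/V_R$. If $\tilde w_i$ lies in the first copy, then $\mu_i$ is not the identity, so it fixes no site of $\eta$.

Suppose $\delta^*$ has type (II). Then $\mu_i\eta=\eta$ is impossible, so each $\tilde w_i$ lies in the second copy and $\mu_i\eta=\eta'$. Thus $\mu_i(x)$ is the unique site of $\eta'$ on the line of $x$. As $x\notin V_R$, all the $\mu_i$ coincide.

Suppose $\delta^*$ has type (I). Then each $\tilde w_i$ lies in the first copy, and $\mu_i$ preserves $\eta+\eta'$. For each $w\in\eta$, either $w$ or $\mu_iw$ lies in $\eta'$. So $\eta'$ has exactly one site on each of the four lines. For $w\in\eta\setminus\eta'$, every $\mu_i$ interchanges $w$ with that site. Again all the $\mu_i$ coincide, and they have order 2.

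Call the common map $\mu$. Any neutral $\delta$ shares a regular step with $\delta^*$. Lemma 2 at that step gives (a) in the first case and (b) in the second. QED

**Lemma 4.** *Let $Z=(X,Y)\in\Sigma$. If property (a) of Lemma 3 holds at $Z$, then $Y=\mu X$. If property (b) holds at $Z$, then $k-N\in\{0,2\}$.*

*Proof.* We first make an observation on good moves. Since $j$ has odd order, $j\neq0$ implies $2b\ne0$ and $2(b+x-y)\ne0$. So there is only one way to split the sites of a good move into two pairs with equal sums. Reversing the move changes $j$ to $-j\ne j$, whereas applying $\mu$ to it preserves $j$.

Assume (a), and let $x\in X$. At least $(m-1)/2$ values of $b$ have $x+b\notin X$. By Lemma 1 there is a good move $\eta=(x,y,b)$. Its response has type (II) and has the sites $\mu\eta$. By the observation, $\mu x\in Y$. Hence $Y=\mu X$.

Assume (b). Then $\mu$ is a reflection $x\mapsto c-x$, or the translation by $c=h=\kappa/2$. Partition $G$ into the three $\mu$-invariant sets
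$$U=X+\mu X,\qquad F=X\cap\mu X,\qquad E=G\setminus(X\cup\mu X).$$
Then $|E|-|F|=k-N\geq 0$.

Call a good move *generic* if $x,y,b$ are independent modulo $c$. When $\mu$ is a reflection, we also require that $(w'-w)(w'+w-c)\ne0$ for all $w\in\{x,y\}$ and $w'\in\{x',y'\}$. By Lemma 1(b), a random move is almost surely generic. We claim:

(∗) The step of a generic move $\eta$ is $(A\cup\mu A,\emptyset)$, where $\emptyset\ne A\subset\eta\cap U$. If $\mu$ is a reflection, then $A=\eta$.

The sets $\eta$ and $\mu\eta$ are disjoint, and the first component of the step is $\mu$-invariant. So the response has type (I), and $\eta'=(\eta\setminus A)\cup\mu A$ for some nonempty $A\subset\eta$.

If $A=\eta$, the observation shows that $\eta'$ is the reverse of the move $\mu\eta$. Hence $A\subset U$.

If $A\ne\eta$, then $\eta'$ undoes $\eta$ on $\eta\setminus A$. Up to a scalar, the only linear relation mod $c$ among the sites of $\eta$ is $x+y=x'+y'$. This determines which sites $\eta'$ removes and which it adds. For a translation, $\eta'$ removes $\mu w$ exactly when $\eta$ adds $w$, so again $A\subset U$. For a reflection, $\eta'$ removes $\mu w$ exactly when $\eta$ removes $w$. Then $A=\{w,w'\}$, and the step replaces $w,c-w$ by $w',c-w'$. This gives
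$$0=j(\eta)+j(\eta')=(w'-w)(w'+w-c),$$
contrary to genericity. So (∗) holds.

Next we show that $E$ is finite. Suppose not. Put
$$s=\min(|E|,N),\qquad\nu_E(b)=\#\{x\in X:x+b\in E\}.$$
The mean of $\nu_E$ is at least $s/6$. Indeed, if $N\ge2^a$, each coset of $G_0$ has at least $N/2^{a+1}$ points of $X$. The mean is then at least $N|E|/2\kappa$, and $\max(|E|,N)\ge\kappa/3$. If $N<2^a$, each coset has at least $m-2$ points of $E$.

*Let $\mu$ be a reflection.* Suppose first that $s/N$ is not infinitesimal. Then
$$\sum_b\nu_E(b)\,\nu(-b)\ge\sum_b\nu_E(b)^2\ge ms^2/36,$$
so a random move has $x'\in E$ with positive probability.

If $s/N$ is infinitesimal, then $N/\kappa$ is infinitely close to $1/2$. Fix $x'\in E$ outside the span of $c$, and choose $(y,b)\in G\times G_0$ uniformly. By Lemma 1, $(x'-b,y,b)$ is a generic good move with positive probability.

In both cases some generic move has a site outside $U$, contrary to (∗).

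*Let $\mu$ be the translation.* The number of $w\notin E$ with $w+b\in E$ is an even function of $b$. It lies between $\nu_E(b)$ and $2\nu_E(b)$, so $\nu_E(-b)\ge\nu_E(b)/2$. Hence there are at least $\frac12m(s/6)^3$ quadruples $(x,\tilde x,y,b)$ with
$$x,\tilde x,y\in X,\qquad x+b,\ \tilde x+b,\ y-b\in E.$$
They account for a non-infinitesimal fraction of $X^3\times G_0$ or of $E^3\times G_0$. So we can choose one with $x,\tilde x,y,b$ independent, for which $(x,y,b)$ and $(\tilde x,y,b)$ are good moves.

For the first of these moves, (∗) gives $A\subset\{x,y\}$. The step preserves the sum of $X$, so $A=\{x,y\}$. It also preserves the number of points in each coset of $G_0$, and $h\notin G_0$. So $x-y\in h+G_0$. In the same way $\tilde x-y\in h+G_0$.

Carry out the first step. This replaces $x,y$ by $x+h,y+h$, and leaves $U$ and $E$ unchanged. Now $(\tilde x,y+h,b)$ is a generic good move of the new set. The sum of the two steps is neutral at $Z$ or has empty first component, so the second step also has $\mu$-invariant first component. The same reasoning therefore applies to it, and gives $\tilde x-y-h\in h+G_0$. Thus $h\in G_0$, a contradiction.

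So $E$ and $F$ are finite. Let $L$ be the span of $c$, $E$ and $F$. Take a generic move with $x,y,b$ independent mod $L$. Its step is neutral, so eq.(3) gives
$$0=\langle X,A\cup\mu A\rangle+\epsilon(A\cup\mu A)=\langle U,A\rangle+\sum_{w\in A}[w-\mu w].$$
We have $U=G+(E\cup F)$, and $\sum_{d\in G}[d]$ is $[h]$ or $0$. So this is a finite relation. Fix $w\in A$. The terms on its line mod $L$ are the $[w-z]$ for $z\in E\cup F$, together with $[2w-c]$ if $\mu$ is a reflection.

By Lemma 2, $|E\cup F|=0$ for the translation and $|E\cup F|=2$ for a reflection. Hence $k-N=|E|-|F|\in\{0,2\}$. QED

Call $X\in\mathcal X$ *rigid* if
$$\epsilon(X+\delta_1)=\epsilon(X+\delta_2),\quad|\delta_1|+|\delta_2|\le16\quad\Longrightarrow\quad\delta_1=\delta_2.$$
Our hypothesis on $k$ excludes case (b). So Lemmas 3 and 4 give:

(A) After $R$ or any larger finite number of steps, a play is almost surely at a pair $(X,\mu X)$ with $X$ rigid.

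Since $\epsilon$ is invariant under maps $\mu(x)=\pm x+c$, the definition of a coupling gives:

(B) Let $(X,\mu X)\in\Sigma$ with $X$ rigid, and let $\eta$ be an allowed move of $X$. Then only (II) can hold, with $\eta'=\mu\eta$. In particular $(X+\eta,\mu(X+\eta))\in\Sigma$.

A *walk* is a sequence of random moves. The diagonal of $\mathcal X$ is a coupling, and its plays with $\eta'=\eta$ are the walks. By (A), a walk of finite length at least $R$ almost surely ends at a rigid set. Let $\mathcal G$ be the graph whose vertices are the rigid sets and whose edges are the allowed moves.

**Lemma 5.** *There is a component $\mathcal R$ of $\mathcal G$ such that a walk of length $R$, from any $X\in\mathcal X$, almost surely ends in $\mathcal R$.*

*Proof.* We first show that $\mathcal X$ is connected by allowed moves. Let $X,X'\in\mathcal X$. Identify each coset of $G_0$ with $\mathbb Z/m$, in steps of $2^a$. In each coset, lift the points of $X$ and of $X'$ to increasing periodic sequences $(x_i)$ and $(x_i')$ of integers.

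The total displacement $\sum(x_i'-x_i)$, taken over one period in every coset, is divisible by $m$. By relabelling in one coset we make it zero. If $X\ne X'$, some point has $x_i'>x_i$. If its right neighbour is occupied, that neighbour has the same property. No coset is full, so some such point has a vacancy on its right.

In the same way, some point with $x_i'<x_i$ has a vacancy on its left. The two vacancies are distinct, because the sequences $(x'_i)$ increase. Filling them is an allowed move with $b=2^a$, and it reduces $\sum|x_i'-x_i|$. This proves connectivity.

Two sets differing in finitely many sites have the same good moves, apart from $O(Nm)$ of them. This is an infinitesimal fraction. Let $\xi$ and $\xi'$ be independent walks of length $R$ from $X$. Almost surely they can be performed one after the other, in either order. Up to an infinitesimal error, each order has the law of a walk of length $2R$.

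So $X+\xi$ and $X+\xi'$ are almost surely both joined in $\mathcal G$ to $X+\xi+\xi'$. Hence one component $\mathcal R(X)$ contains $X+\xi$ almost surely. It is defined internally as the component of probability greater than $1/2$.

If $\eta$ is an allowed move of $X$, then $X+\xi$ and $X+\eta+\xi$ are almost surely rigid and adjacent. So $\mathcal R(X+\eta)=\mathcal R(X)$. By connectivity, $\mathcal R(X)$ does not depend on $X$. QED

*Proof of Proposition 3.* Choose any $X_*\in\mathcal R$. Let $\Sigma$ be a nonempty coupling, and run a play of length $2R$ in it. By (A) and (B), the last $R$ steps almost surely have type (II). In those steps the first component therefore performs a walk.

By (A) and Lemma 5, the play almost surely ends at a pair $(X,\mu X)\in\Sigma$ with $X\in\mathcal R$. Applying (B) along a path in $\mathcal R$ gives $(X_*,\mu X_*)\in\Sigma$. QED

## 4  Conclusion

We have classified the physical invariants of $A_r^{(1)}$ at all heights with large odd part, away from the levels $r-1$, $r+1$ and $r+3$. They are the simple current invariants and their conjugates. All of these come from module categories [5], so in this range the three conditions on eq.(1) already guarantee such a realization.

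The three exceptional levels appear in Lemma 4. They are the levels at which a translation or a reflection can exchange the occupied and empty sites of a configuration, outside at most two fixed points.

Gannon's prediction is not settled in full. Proposition 2 needs the odd part of the height, and so we do not reach the heights $2^am$ with $m<m_0$ outside case (ii). We have not classified the invariants at the three exceptional levels. Finally, $m_0$ comes from a compactness argument, and we have not computed it.
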